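# An Efficient Approximation Scheme for Covering Simple Orthogonal Polygons with Rectangles

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a (1+ε)-approximation algorithm for covering a simple orthogonal polygon with the minimum number of axis-parallel rectangles. It runs in time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$. The best previous ratio was 2 (Franzblau, 1989). The algorithm also applies to covering only the boundary or the corners, and to polygons with up to $\delta(\varepsilon)n$ holes. In simple orthogonal polygons we further obtain a PTAS for covering an arbitrary finite point set and a quasi-polynomial approximation scheme for the maximum antirectangle.

A PTAS for the boundary and corner problems was announced by Basu Roy, as a consequence of a planar support theorem. We show that this theorem is false as stated. Our proofs do not use planar supports or local search.

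## 1. Introduction

A *polygon* $P$ is a compact connected region bounded by $h+1$ disjoint simple closed axis-parallel curves. It has $n$ vertices and $h$ holes, and is *simple* if $h=0$. A *box* is a product of two closed intervals, possibly degenerate. A *rectangle* is a box of positive area. We study the following problems.

- **Interior Cover** and **Boundary Cover**: cover $P$, respectively $\partial P$, with the fewest rectangles contained in $P$.
- **Point Cover**: cover a given finite set $X\subseteq P$ with the fewest boxes contained in $P$.
- **Corner Cover**: Point Cover with $X$ the vertex set of $P$. Allowing degenerate boxes makes no difference when all maximal boxes have positive area, as assumed in [3].
- **Maximum Antirectangle**: find a largest set of points of $P$, no two of which lie in a common rectangle contained in $P$.

### Previous results

Interior Cover and Boundary Cover are NP-hard for simple polygons (Culberson and Reckhow [7]). With holes, neither has a PTAS unless P = NP (Berman and DasGupta [4]).

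Interior Cover is solvable exactly for vertically convex polygons (Franzblau and Kleitman [11]). To my knowledge, the best approximation ratios are 2 for simple polygons (Franzblau [10]) and $O(\sqrt{\log n})$ in general (Kumar and Ramesh [15]). The best ratio I know for Maximum Antirectangle in simple polygons is also 2; see [10] and [5, Theorem 3.8].

For Boundary Cover and Corner Cover, [4] gives 4-approximations. For simple polygons, Basu Roy [3] announced a local-search PTAS for these two problems, with running time $n^{O(1/\varepsilon^2)}$. He also showed that the method does not extend to Interior Cover or Maximum Antirectangle. Section 2 gives a counterexample to the theorem on which his analysis rests.

Recent local-search schemes cover polygons with small pieces [1] or with squares [2]. They rely on a non-piercing property that rectangles lack.

### New results

Let $0<\varepsilon\le 1/2$. All algorithms are deterministic.

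**Theorem 1.** For each of Interior Cover, Boundary Cover and Corner Cover, a solution of size at most
$$(1+\varepsilon)\,\mathrm{OPT}+(1/\varepsilon)^{O(1/\varepsilon)}\,h$$
can be computed in time $2^{(1/\varepsilon)^{O(1)}}n^{O(1)}$. In particular, all three problems have an efficient PTAS on simple polygons.

Since $\mathrm{OPT}\ge (n-4h)/8$ (Section 6), the ratio $1+\varepsilon$ is also attained whenever $h\le \varepsilon^{C/\varepsilon}n$, for an absolute constant $C$. For Interior Cover and Boundary Cover, the hardness results above show that, unless P = NP, the term in $h$ cannot be dropped and the running time cannot be polynomial in $1/\varepsilon$.

**Theorem 2.** For Point Cover, a solution satisfying the same bound can be computed in time $(n+|X|)^{(1/\varepsilon)^{O(1)}}$.

**Theorem 3.** In a simple polygon, an antirectangle of size at least $(1-\varepsilon)\mathrm{OPT}$ can be computed in time $2^{(\varepsilon^{-1}\log n)^{O(1)}}$.

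### Method

We cut the polygon by horizontal and vertical chords at several scales. At each scale we apply a separator theorem to a graph that records which horizontal and vertical blocks meet along the boundary.

Many rectangles may still join different components. However, each joins only two, and each component has few ways of interacting with the rest. At a suitable scale, the remaining interaction is described by a linear program with few linking constraints, which can be rounded cheaply.

Several ingredients are standard:

- the clique formulation [6];
- slices and pixels, as in [12];
- approximation by separators [16];
- the shifting argument [13], here applied to scales;
- dynamic programming over neighbourhood types, as for clique-width [14];
- rounding a basic solution of a configuration LP, as in bin packing [9].

Besides polynomial-time linear programming, we use one external result.

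**Separator theorem.** Given a $v$-vertex graph embedded in an orientable surface of genus $g$, and $r\ge1$, one can find in polynomial time a set of $O(\sqrt{gv}+v/\sqrt r)$ vertices whose removal leaves components with at most $r$ vertices each.

This follows by removing $O(\sqrt{gv})$ vertices to make the graph planar (Djidjev and Venkatesan [8]) and then applying Lipton and Tarjan [16].

## 2. Planar supports need not exist

Let $\mathcal R$ be a family of maximal rectangles of $P$. A *support* for $(\mathcal R,\partial P)$ is a graph on $\mathcal R$ in which, for every $p\in\partial P$, the rectangles containing $p$ induce a connected subgraph. Theorem 1 of [3] (arXiv version) states that a planar support exists whenever $P$ is simple.

**Proposition 4.** There is a simple polygon with a family of 20 maximal rectangles that has no planar support.

*Proof.* Put $t_i=(i,6-i)$ for $1\le i\le5$ and $s_j=(-j,j-11)$ for $1\le j\le10$. Let $R_{ij}$ be the rectangle with opposite corners $s_j$ and $t_i$, and let $P=\bigcup_{i,j}R_{ij}$. All these rectangles contain a neighbourhood of the origin, so $P$ is simple.

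The $t_i$ are coordinatewise maximal points of $P$, and the $s_j$ are coordinatewise minimal. Hence every $R_{ij}$ is a maximal rectangle, and among these fifteen boundary points it contains only $t_i$ and $s_j$.

Identify the indices $i$ with the vertices of $K_5$ and the indices $j$ with its edges. Let $\mathcal R=\{R_{ij}: i\text{ is an end of }j\}$. In any support, $t_i$ forces the four rectangles with first index $i$ to induce a connected subgraph. The point $s_j$ forces the two rectangles with second index $j$ to be adjacent. So every support has a $K_5$ minor. ∎

Boundary points close to $t_i$ and $s_j$ give the same constraints, so ignoring the vertices of $P$ does not help.

The family of all 50 maximal rectangles of this polygon does have a planar support, the $5\times10$ grid. Thus the example refutes the hereditary lemma of [3]. The local-search analysis needs supports for subfamilies, because it is applied to the union of two solutions. We do not decide whether that local-search algorithm is nevertheless a PTAS.

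## 3. The decomposition theorem

Fix a nonempty finite set $X\subseteq P$ of *targets*. Write $\operatorname{box}(K)$ for the bounding box of a set $K$. The *visibility graph* on $X$ joins distinct targets $p,q$ when $\operatorname{box}(p,q)\subseteq P$. Cliques always refer to this graph and are nonempty.

**Lemma 5.** A nonempty set $K\subseteq X$ is a clique if and only if $\operatorname{box}(K)\subseteq P$.

*Proof.* Sufficiency is clear. Let $K$ be a clique and $z\in\operatorname{box}(K)$. Some two opposite closed quadrants at $z$ both meet $K$. Otherwise two adjacent closed quadrants would miss $K$, and hence so would a closed axis-parallel half-plane containing $z$. Thus $z\in\operatorname{box}(p,q)\subseteq P$ for some $p,q\in K$. ∎

Point Cover is therefore the problem of covering $X$ with the fewest cliques.

Suppose $A\subseteq X'\subseteq X$. Two points of $A$ are in the same *class of $A$* if they have the same neighbours in $X'\setminus A$. The set $X'$ will always be the one given by the next theorem.

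**Theorem 6.** Let $\mathcal A$ be a given cover of $X$ by $N$ cliques, and let $\lambda,\rho\ge2$ be integers. Put
$$k_i=\lambda\rho^i,\qquad b_i=2\lambda^4k_i,\qquad \Delta=2\rho\lambda^4,\qquad W=N+\lambda^4k_\lambda h .$$
In time polynomial in $n,|X|,N,\lambda,\rho$, one can compute a set $X'\subseteq X$ and partitions $\mathcal P_0,\dots,\mathcal P_\lambda$ of $X'$, each refining the next, with these properties.

- **(a)** $X\setminus X'$ is covered by $O(W/\lambda)$ cliques, which are also computed.
- **(b)** $|\mathcal P_i|\le 1+8W/k_i$, and each part of $\mathcal P_{i+1}$ contains at most $\Delta$ parts of $\mathcal P_i$.
- **(c)** Each part of $\mathcal P_i$ meets at most $b_i$ members of $\mathcal A$.
- **(d)** Each clique meets at most two parts of $\mathcal P_0$.
- **(e)** Each part of each $\mathcal P_i$ has at most $w=C_0\lambda^{64}$ classes, where $C_0$ is an absolute integer constant.

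It will be important that $w$ does not depend on $\rho$.

## 4. Proof of the decomposition theorem

Every definition and statement made for the horizontal direction has a vertical counterpart, which we use freely.

### 4.1 General position and chords

Replace coordinates by their ranks, so that vertices and targets are integer points. Move the edges of $P$ outwards by distinct amounts in $(1/8,1/4)$, and let $U\supset P$ be the interior of the resulting polygon. It still has $h$ holes.

An integer box lies in $U$ if and only if it lies in $P$. Indeed, an integer box not contained in $P$ contains a point at $\ell_\infty$-distance at least $1/2$ from $P$. So we may test visibility in $U$.

For each member of $\mathcal A$, take its bounding box and move its sides outwards, using $4N$ distinct amounts in $(0,1/8)$. These *reference boxes* lie in $U$. The edges of $U$ and the sides of the reference boxes now lie on pairwise distinct lines.

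Between any two consecutive parallel such lines, choose one *cut line* containing no target. A *chord* is a component of the intersection of $U$ with a cut line. Distinct chords have distinct endpoints. By definition:

**(F1)** A horizontal chord that meets a box $R\subset U$ crosses $R$ from its left side to its right side.

For each hole, choose a chord going left from its leftmost edge and a chord going down from its lowest edge. Let $\Gamma_*$ be this set of $2h$ chords.

**(F2)** Let $J$ be a closed polygonal curve in $U$ that avoids the horizontal chords of $\Gamma_*$. Then $J$ has winding number zero around every point outside $U$. In particular, $J$ cannot cross a chord of either direction exactly once while otherwise avoiding it.

To see this, note that the horizontal chord of a hole joins it to the exterior or to a hole extending further left. So the complement of $U$, together with these chords, is connected, unbounded and disjoint from $J$. This proves the first claim. A single crossing would give different winding numbers at the two ends of a chord, which proves the second.

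### 4.2 Nested cuts

Let $\Gamma$ be a set of chords. Its *H-blocks* are the components of $U$ minus the horizontal chords of $\Gamma$. The *weight* of an H-block is the number of horizontal sides of reference boxes that it contains. These weights sum to $2N$. *V-blocks* and their weights are defined symmetrically.

**Lemma 7.** One can compute chord sets $\Gamma_0\supseteq\dots\supseteq\Gamma_\lambda\supseteq\Gamma_*$ such that:

- $m_i:=|\Gamma_i|\le 8W/k_i$;
- every block of $\Gamma_i$ has weight less than $2k_i$;
- every H-block of $\Gamma_{i+1}$ contains at most $2\rho$ H-blocks of $\Gamma_i$.

*Proof.* Cut $U$ along all horizontal chords. Form a graph whose nodes are the resulting regions and whose edges are the chords.

Each slab determined by the horizontal cut lines contains just one horizontal edge or reference side. So each node has degree at most 3 and weight at most 1. Deleting the edges in $\Gamma_*$ leaves a forest, since a cycle would contradict (F2). Cutting $U$ along further chords corresponds to deleting further edges.

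For $i=\lambda,\lambda-1,\dots,0$, process each current tree as follows. Root it at a node of degree at most 1. While some non-root node has a subtree of weight at least $k_i$, choose a deepest such node and delete its parent edge.

Every detached subtree has weight in $[k_i,2k_i-1]$, and the remaining tree has weight at most $k_i$. Thus round $i$ deletes at most $2N/k_i$ edges. It splits a tree of weight less than $2k_{i+1}$ into at most $2\rho$ trees.

Do the same vertically, and let $\Gamma_i$ consist of all chords deleted by the end of round $i$. Then
$$m_i\le 2h+\sum_{j\ge i}4N/k_j\le 2h+8N/k_i\le 8W/k_i .\qquad∎$$

We call the blocks of $\Gamma_i$ the blocks of *level $i$*. There are at most $m_i+1$ of each direction. Write $H_i(p)$ and $V_i(p)$ for the blocks containing a target $p$.

### 4.3 The block graph

The endpoints of the chords of $\Gamma_i$ divide $\partial U$ into *arcs*. If $m_i=0$, there is one arc. Otherwise every boundary component contains an endpoint, and there are $2m_i$ arcs.

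Each arc runs along exactly one H-block and one V-block. Let $G_i$ be the bipartite multigraph on the level-$i$ blocks that has one edge for each arc, joining these two blocks.

The graph $G_i$ embeds in the orientable surface of genus $h$. To construct the embedding, glue two copies of $\overline U$ along their boundaries. In the first copy, draw inside each H-block a star reaching the midpoints of its arcs. In the second copy, do the same for the V-blocks.

A *cell* of level $i$ is a component of $U$ minus all chords of $\Gamma_i$. It is a *rim cell* if an arc runs along it, and an *inner cell* otherwise. Each arc runs along exactly one cell. This gives:

**(F3)** The H-block and V-block containing a rim cell are adjacent in $G_i$. The number of rim cells in a block is at most its degree.

We also need:

**(F4)** An inner cell is an open rectangle whose closure lies in $U$ and whose four sides lie on chords of $\Gamma_i$.

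Indeed, the closure of an inner cell misses $\partial U$. Take a maximal open rectangle in the cell. The relative interior of each side meets a chord of $\Gamma_i$. By (F1), that chord is parallel to the side and contains it. So the rectangle is the whole cell.

### 4.4 Discarding targets

A vertical *rung* is a vertical segment in $U$ that joins two horizontal chords of $\Gamma_0$ and meets no other horizontal chord of $\Gamma_0$. Horizontal rungs are symmetric. A target is *sandwiched* if it lies on a rung of either direction.

**Lemma 8.** The sandwiched targets can be covered by $3m_0$ cliques.

*Proof.* For every pair of horizontal chords joined by a rung, choose one such rung. The chosen rungs do not cross. Contracting the chords gives a simple planar graph, so the number of such pairs is at most three times the number of horizontal chords of $\Gamma_0$.

Fix a pair and consider its rungs that contain targets. If there is only one, its targets form a clique. If there are more, let $Q$ be the rectangle between the leftmost and the rightmost. The boundary of $Q$ lies in $U$. Moving its top and bottom sides slightly inwards gives a curve that avoids all horizontal chords of $\Gamma_0$. By (F2), $Q\subset U$, so the targets on these rungs form a clique.

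The other direction is symmetric. ∎

Since $\Gamma_i\subseteq\Gamma_0$, the following holds at every level $i$.

**(F5)** Let $p$ be a target that is not sandwiched. Then $H_i(p)$ and $V_i(p)$ are adjacent in $G_i$. Moreover, if $p$ lies in a box $R\subset U$ with no side on a cut line, then the top or the bottom side of $R$ lies in $H_i(p)$.

For the first claim, (F4) shows that $p$ is in a rim cell, and (F3) applies. For the second, one of the two vertical segments from $p$ to the top and bottom of $R$ meets no horizontal chord of $\Gamma_i$.

Next we choose a set $Z_i$ of level-$i$ blocks. If $m_i=0$, then $G_i$ is a single edge, and we put $Z_i=\emptyset$. Otherwise $Z_i$ consists of:

- all blocks of degree greater than $\lambda^2$ in $G_i$;
- the set given by the separator theorem for $G_i$ with $r=\lambda^4$.

In this case $G_i$ has $O(W/k_i)$ vertices and edges. Also $h\le W/(\lambda^4k_i)$. Hence
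$$|Z_i|=O\!\left(\frac{W}{\lambda^2k_i}\right).$$

Let $X'$ be the set of targets $p$ that are not sandwiched and satisfy $H_i(p),V_i(p)\notin Z_i$ for all $i$.

By (F5) and Lemma 7, the non-sandwiched targets in a level-$i$ block meet fewer than $2k_i$ members of $\mathcal A$, and those members cover them. So $X\setminus X'$ is covered by
$$3m_0+\sum_{i=0}^{\lambda}2k_i|Z_i|=O(W/\lambda)$$
cliques. This proves (a).

### 4.5 The partitions

Put $p,q\in X'$ in the same part of $\mathcal P_i$ if, for every $j\ge i$, the blocks $H_j(p)$ and $H_j(q)$ lie in the same component of $G_j-Z_j$.

These partitions are nested. Points of $X'$ in the same level-$i$ H-block lie in the same part of $\mathcal P_i$, and each part meets at most $\lambda^4$ such blocks.

With Lemma 7, this gives (b). With the bound of $2k_i$ members of $\mathcal A$ per block, it gives (c).

For a clique $K$, apply (F5) to $\operatorname{box}(K)$. It shows that $K\cap X'$ lies in at most two level-0 H-blocks. This gives (d).

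### 4.6 Each part has few classes

Fix a level $i$ and a part $A\in\mathcal P_i$. In this subsection, "chord" means a chord of $\Gamma_i$, and cells are of level $i$.

A *piece* of a horizontal chord $c$ is a closed segment of $c$ between two consecutive crossings with vertical chords. Slide a piece upwards until it first meets $\partial U$ or another horizontal chord. The $y$-coordinate it reaches is its *ceiling*. Let $\Theta(c)$ be the set of ceilings of the pieces of $c$. For a vertical chord $d$, define $\Theta(d)$ in the same way, sliding to the right.

**Lemma 9.** Let $B$ be a level-$i$ H-block of degree at most $\lambda^2$. At most $2\lambda^2$ horizontal chords have $B$ directly above them. Each such chord $c$ satisfies $|\Theta(c)|\le2\lambda^2+1$.

*Proof.* The left endpoint of such a chord is an end of an arc along $B$. This gives the first bound.

Distinct pieces of $c$ have distinct cells directly above them. Suppose instead that two pieces have the same cell above. Join points just above them by a horizontal segment, and also by a path inside that cell. The resulting closed curve lies in $B$ and crosses a vertical chord between the two pieces exactly once. This contradicts (F2).

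So by (F3), at most $\lambda^2$ pieces have a rim cell above. The other pieces form at most $\lambda^2+1$ consecutive runs. Adjacent pieces in a run have the same ceiling: by (F4), both ceilings equal the height at which the upward ray from their common endpoint next meets a horizontal chord. ∎

We now define the *south-west label* of $p=(p_x,p_y)\in A$. Suppose all three of the following hold.

- The downward ray from $p$ meets a horizontal chord before $\partial U$. Let $c$ be the first one.
- The leftward ray from $p$ meets a vertical chord before $\partial U$. Let $d$ be the first one.
- The chords $c$ and $d$ cross at a point $z$, and $\operatorname{box}(p,z)\subset U$.

Then the label is
$$\bigl(c,\ d,\ \{t\in\Theta(c):t>p_y\},\ \{t\in\Theta(d):t>p_x\}\bigr).$$
Otherwise the label is *void*. Labels for the other three diagonal directions are defined by reflection.

The part $A$ meets at most $\lambda^4$ blocks, each of degree at most $\lambda^2$. The block directly above $c$ is $H_i(p)$. So Lemma 9 leaves $O(\lambda^6)$ choices for $c$, and then $O(\lambda^2)$ choices for the third entry. The same holds for $d$ and the fourth entry. Hence there are $O(\lambda^{16})$ labels per direction and $O(\lambda^{64})$ quadruples of labels. The next lemma therefore proves (e).

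**Lemma 10.** Suppose $p,p'\in A$ have the same four labels. If $q\in X'\setminus A$ is adjacent to $p$, then it is adjacent to $p'$.

*Proof.* For some $j\ge i$, the blocks $H_j(p)$ and $H_j(q)$ lie in different components of $G_j-Z_j$. By (F5), these components contain $V_j(p)$ and $V_j(q)$, respectively. Equal or adjacent level-$i$ blocks are contained in equal or adjacent level-$j$ blocks. Consequently,
$$\text{neither of }H_i(p),V_i(p)\text{ is equal or adjacent to either of }H_i(q),V_i(q).\tag{1}$$

Let $R=\operatorname{box}(p,q)\subset U$. By symmetry, assume that $q$ is south-west of $p$. By (1) and (F1), $R$ is crossed by a horizontal chord and by a vertical chord. Let $c$ be the highest such horizontal chord, let $d$ be the rightmost such vertical chord, and let $z\in R$ be their crossing.

The south-west label of $p$ is then not void, and its chords are $c$ and $d$. So the same is true for $p'$.

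The lines through $z$ divide $\operatorname{box}(p',q)$ into four boxes. The south-west one lies in $R$. The north-east one is $\operatorname{box}(p',z)$, which lies in $U$ by the definition of the label. The other two are symmetric to each other, so it suffices to prove
$$[q_x,z_x]\times[z_y,p'_y]\subset U.\tag{2}$$

The corner $(q_x,p_y)$ of $R$ lies in $H_i(p)\cap V_i(q)$. By (1) and (F3), its cell is inner. By (F4) and the choice of $c$, the bottom side of this cell is a piece of $c$. This piece contains $(q_x,z_y)$ and has ceiling greater than $p_y$.

The rest of the segment $[q_x,z_x]\times\{z_y\}$ is covered by pieces of $c$ contained in $R$. Their ceilings also exceed $p_y$, because $R\subset U$ and no horizontal chord meets $R$ above $c$.

Since $p$ and $p'$ have the same label, all these ceilings exceed $p'_y$. This proves (2). ∎

All the constructions above take polynomial time. This completes the proof of Theorem 6.

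## 5. From the decomposition to a cover

Let $\theta\le N$ be the minimum number of cliques covering $X$. Apply Theorem 6 with
$$\rho=\lambda^5w^4=\lambda^{O(1)}.$$
Call the parts of $\mathcal P_0$ *leaves*, and let $\mu$ be the largest size of a leaf.

**Theorem 11.** A cover of $X$ by at most
$$\theta+O(N/\lambda)+\lambda^{O(\lambda)}h$$
cliques can be computed in time $(\mu+2)^{\lambda^{O(1)}}(n+|X|+N)^{O(1)}$.

We have $W/\lambda= N/\lambda+\lambda^{O(\lambda)}h$. By (a), it suffices to cover $X'$ with $\theta+O(W/\lambda)$ cliques. We may assume $X'\neq\emptyset$.

In this section, a *cover* of $A\subseteq X'$ is a multiset of cliques whose union is exactly $A$. It is *tame* if every leaf meets at most $\lambda b_0$ of its cliques.

**Lemma 12.** $X'$ has a tame cover of size at most $(1+2/\lambda)\theta$.

*Proof.* Start with a minimum cover of $X'$. By (d), at most $2\theta/(\lambda b_0)$ leaves meet more than $\lambda b_0$ of its cliques. Remove the points of these leaves from all cliques. By (c), each of these leaves can be covered separately with at most $b_0$ cliques. ∎

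### 5.1 Types and profiles

For a clique $K\subseteq A\subseteq X'$, define its *$A$-type* as
$$T_A(K)=\{q\in X'\setminus A: K\cup\{q\}\text{ is a clique}\}.$$
By Lemma 5, the type depends only on $\operatorname{box}(K)$, which is spanned by at most four points of $K$. The type is determined by the classes of those points. So a set with $u$ classes has at most $u^4$ types. They can be listed by examining the cliques of size at most four.

**Lemma 13.** Let $A,A'\subseteq X'$ be disjoint, and let $K\subseteq A$ and $K'\subseteq A'$ be cliques. Whether $K\cup K'$ is a clique depends only on $T_A(K)$ and $T_{A'}(K')$. If it is a clique, its $(A\cup A')$-type is $T_A(K)\cap T_{A'}(K')$. Also, $T_{A\cup A'}(K)=T_A(K)\setminus A'$.

*Proof.* The union is a clique exactly when $K'\subseteq T_A(K)$. So $K$ can be replaced by any clique of the same type, and then so can $K'$. The two formulas follow from the definition. ∎

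The *profile* of a cover of $A$ records how many of its cliques have each $A$-type.

**Lemma 14.** Within the time bound of Theorem 11, one can compute, for every part $A$ of every $\mathcal P_i$, all profiles of tame covers of $A$ and one tame cover with each profile.

*Proof.* Let $A$ be a leaf. Replacing a clique $K$ by $A\cap\operatorname{box}(K)$ preserves its type, and there are at most $\mu^4$ cliques of this form. Enumerate all multisets of at most $\lambda b_0=2\lambda^6$ of them, and keep one cover for each profile that occurs.

For any other part, merge the at most $\Delta$ parts that it contains at the previous level, one at a time. Consider one merge, of disjoint sets $A$ and $A'$, each a union of leaves.

The tame covers of $A\cup A'$ are exactly those obtained from a tame cover of $A$ and a tame cover of $A'$ as follows. Choose a matching between their cliques in which the union of each matched pair is a clique, and replace each pair by its union.

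By Lemma 13, the feasibility of this operation and the resulting profile depend only on the two profiles and on the number of matched pairs for each pair of types. Enumerate these data and apply them to the stored covers.

Every set that occurs has at most $\Delta w$ classes, and hence at most $\tau=(\Delta w)^4$ types. It contains at most $\Delta^\lambda$ leaves, so its tame covers have at most $\beta=\lambda b_0\Delta^\lambda$ cliques. Each merge therefore examines at most $(\beta+1)^{2\tau+\tau^2}=2^{\lambda^{O(1)}}$ cases. ∎

If $|\mathcal P_\lambda|=1$, Lemma 14 gives a minimum tame cover of $X'$, and Lemma 12 finishes the proof. So assume $|\mathcal P_\lambda|\ge2$. Then (b) implies
$$|\mathcal P_i|\le16W/k_i\quad\text{for all }i.\tag{3}$$

### 5.2 A linear program for each scale

Fix $i\in\{0,\dots,\lambda-1\}$. For $A\in\mathcal P_i$, let $A^+\in\mathcal P_{i+1}$ be the part containing it. The *port* of a clique $K\subseteq A$ is
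$$\bigl(A^+,\,T_{A^+}(K)\bigr)=\bigl(A^+,\,T_A(K)\setminus A^+\bigr).$$
By (e) and (3), the number $s$ of ports satisfies
$$s\le 16Ww^4/k_{i+1}.\tag{4}$$

Two ports are *compatible* if they belong to different parts of $\mathcal P_{i+1}$ and the union of two cliques with these ports is a clique. By Lemma 13, the choice of the two cliques does not matter. A *link* is a set consisting of one port or of two compatible ports.

Use a variable $x_\ell\ge0$ for every link $\ell$. Use a variable $y_{A,F}\ge0$ for every $A\in\mathcal P_i$ and every profile $F$ of a tame cover of $A$. The profile determines the number $a_\pi(A,F)$ of cliques with port $\pi$. The program $\mathrm{LP}_i$ is
$$
\begin{aligned}
\text{minimize}\quad&\sum_\ell x_\ell\\
\text{subject to}\quad&\sum_F y_{A,F}=1&&\text{for every }A\in\mathcal P_i,\\
&\sum_{A,F}a_\pi(A,F)\,y_{A,F}\le\sum_{\ell\ni\pi}x_\ell&&\text{for every port }\pi .
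\end{aligned}
$$
It is feasible, because every part has a tame cover and every single port is a link.

**Lemma 15.** For some $i$, the value of $\mathrm{LP}_i$ is at most $(1+1/\lambda)(1+2/\lambda)\theta$.

*Proof.* Let $\mathcal K$ be the cover from Lemma 12. Call a clique *$i$-critical* if it meets two parts of $\mathcal P_i$ but only one part of $\mathcal P_{i+1}$. A clique is critical for at most one $i$. So for some $i$, at most $|\mathcal K|/\lambda$ cliques of $\mathcal K$ are $i$-critical. Split each of them into its two intersections with parts of $\mathcal P_i$. The cover remains tame.

By (d), each clique now either lies in one part of $\mathcal P_i$, or meets exactly two, which lie in different parts of $\mathcal P_{i+1}$. In both cases, the ports of its intersections with these parts form a link.

Let $x_\ell$ count the cliques with link $\ell$. For each $A$, set $y_{A,F}=1$ for the profile $F$ of the cover induced on $A$, and set its other variables to zero. This solution is feasible and has the required value. ∎

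**Lemma 16.** For every $i$, one can compute a cover of $X'$ whose size exceeds the value of $\mathrm{LP}_i$ by at most $32W/\lambda$.

*Proof.* Compute an optimal basic solution. It has at most $|\mathcal P_i|+s$ positive variables. Every $A\in\mathcal P_i$ has at least one positive variable $y_{A,F}$. Call $A$ *fractional* if it has more than one. If $f$ parts are fractional and $g$ of the variables $x_\ell$ are positive, then $f+g\le s$.

Cover each fractional part separately with at most $b_i$ cliques, using (c). For every other part, take the stored cover whose profile has $y_{A,F}=1$.

Create $\lceil x_\ell\rceil$ copies of each link $\ell$. The port constraints allow us to assign every clique of the chosen stored covers to a copy of a link containing its port, so that each copy receives at most one clique per port. The cliques assigned to one copy can be replaced by their union, which is a clique.

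The resulting cover has size at most $\sum_\ell x_\ell+g+fb_i$. By (4),
$$g+fb_i\le s\,b_i\le\frac{16Ww^4}{k_{i+1}}\cdot2\lambda^4k_i=\frac{32Ww^4\lambda^4}{\rho}=\frac{32W}{\lambda}.\qquad∎$$

Apply Lemma 16 for every $i$ and keep the smallest cover. Each program has size $2^{\lambda^{O(1)}}|X|^{O(1)}$. By Lemma 15 and $\theta\le W$, the cover has size $\theta+O(W/\lambda)$. This proves Theorem 11.

## 6. Proofs of the main theorems

### Reduction to finitely many targets

Cut $P$ along every maximal horizontal segment in $P$ that contains a horizontal edge. This gives $O(n)$ rectangles, the *horizontal slices*, whose vertical sides lie on $\partial P$. Define vertical slices symmetrically.

If a horizontal slice and a vertical slice have overlapping interiors, they cross each other completely. Their intersection is a *pixel*. Its centre is the intersection of the horizontal midline of the first slice and the vertical midline of the second. The pixels tile $P$.

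Each side of a maximal rectangle overlaps an edge of $P$, and so lies on a cut. Hence every maximal rectangle is a union of pixels.

Every box in $P$ that contains a pixel centre lies in a maximal rectangle: if the box is degenerate, it lies on the midline of a slice. So a set of pixel centres is a clique exactly when the corresponding pixels lie in a common maximal rectangle. Therefore:

- Interior Cover is Point Cover for the set of all pixel centres.
- Boundary Cover is Point Cover for the centres of the pixels that share a segment with $\partial P$.
- Maximum Antirectangle is the maximum independent set problem in the visibility graph of all pixel centres. Indeed, each point of an antirectangle can be replaced by the centre of a pixel containing it.

In these three cases $|X|=O(n^2)$. Let $\mathcal A$ consist of the nonempty sets of targets on the midlines of the slices. Then $N=O(n)$, and every target is the only common point of two members of $\mathcal A$. By (c),
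$$\mu\le b_0^2=4\lambda^{10}.\tag{5}$$
For Corner Cover, let $\mathcal A$ consist of the $n$ singletons. Then (5) holds as well.

Finally, $P$ has $n/2+2-2h$ convex vertices. At least a quarter of them have the same orientation, and no box in $P$ contains two of those. So for all four problems,
$$\mathrm{OPT}\ge(n-4h)/8.\tag{6}$$

### Proof of Theorem 1

By (6), $N=O(\mathrm{OPT}+h)$. Apply Theorem 11 with $\lambda=\lceil C/\varepsilon\rceil$ for a sufficiently large constant $C$. This gives the claimed size. By (5), the running time is $2^{\lambda^{O(1)}}n^{O(1)}$. ∎

### Proof of Theorem 2

Put $\delta=\varepsilon/3$. For a suitable $\lambda=O(1/\varepsilon)$, Theorem 11 turns any cover of size $N$ into one of size at most $\theta+\delta N+\gamma h$, where $\gamma=(1/\varepsilon)^{O(1/\varepsilon)}$.

Start with the cover by singletons. Repeat this step $t=\lceil\log_2|X|\rceil+1$ times, always keeping the smaller of the old and new covers. The final size is at most
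$$\frac{\theta+\gamma h}{1-\delta}+\delta^t|X|\le(1+2\delta)(\theta+\gamma h)+\delta\le(1+\varepsilon)\theta+2\gamma h .$$
The time bound follows from $\mu\le|X|$. ∎

### Proof of Theorem 3

Apply Theorem 6 to the set of all pixel centres, with the cover $\mathcal A$ above and with
$$\rho=2,\qquad \lambda=\max\{\lceil C/\varepsilon\rceil,\ \lceil\log_2 (8N)\rceil\}.$$
Here $W=N$ and $k_\lambda>8N$, so $\mathcal P_\lambda$ has at most one part.

An independent set has at most one point in each clique. So by (a) and (6), passing from $X$ to $X'$ loses $O(N/\lambda)$ points, which is at most $\varepsilon\,\mathrm{OPT}$ for large $C$. We solve the problem on $X'$ exactly.

For every part $A$ and every union $S$ of classes of $A$, we compute a maximum independent subset of $S$. For parts of $\mathcal P_0$, use exhaustive search and (5).

Otherwise, let $A_1,\dots,A_t$ be the parts of the previous level contained in $A$. Enumerate all choices of sets $S_j\subseteq S\cap A_j$, each a union of classes of $A_j$, with no edges between different $S_j$. For each choice, take the union of the stored solutions for the $S_j$. Keep the largest result.

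To see that this is optimal, let $I\subseteq S$ be independent, and let $S_j$ be the union of the classes of $A_j$ that meet $I$. Each class of $A_j$ lies in a class of $A$, so $S_j\subseteq S$. Two classes of different parts have either all or no edges between them, so there are no edges between different $S_j$. This choice is therefore enumerated, and it yields at least $|I|$ points.

There are at most $2^w$ sets $S$ per part, and at most $2^{w\Delta}$ choices for each. The total time is $2^{\lambda^{O(1)}}n^{O(1)}$, as claimed. ∎
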